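\documentclass[10pt,twoside]{amsart}
\usepackage{amssymb}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spo}{\mathfrak{sp}(1)}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Almost K\"ahler structures and holonomy]{Almost K\"ahler structures on locally symmetric and quaternion-K\"ahler manifolds}
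\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete locally symmetric almost K\"ahler manifold of finite volume is shown to be K\"ahler. More generally, every non-flat irreducible symmetric de Rham factor of a complete almost K\"ahler manifold of finite volume is a K\"ahler factor. Almost K\"ahler structures compatible with a compact quaternion-K\"ahler metric are also shown to be parallel. Hence a compact, locally irreducible, strictly almost K\"ahler manifold has restricted holonomy $SO(2m)$ or $U(m)$.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The holonomy group decides whether a Riemannian metric admits a compatible K\"ahler structure. No such test is known for almost K\"ahler structures, and the first metrics for which one would like an answer are the locally symmetric ones. Symmetric spaces of compact type carry no strictly almost K\"ahler structure, even locally (see \cite{HL}, \cite[Proposition 1]{AD}). The same holds for real hyperbolic spaces, by work of Z.~Olszak \cite{Ol}, T.~Oguro and K.~Sekigawa \cite{OS1} and J.~Armstrong \cite{Ar}. On the other hand, such structures do exist on $\mathbb RH^3\times\mathbb R$ \cite{OS2} and on certain Hermitian symmetric spaces of non-compact type \cite{ADM}, \cite{AD}. This leaves the global question whether a compact locally symmetric almost K\"ahler manifold must be K\"ahler. In 1996, N.~Murakoshi, T.~Oguro and K.~Sekigawa gave a positive answer in dimension 4 \cite{MOS}. As far as we know, the question has remained open in every higher dimension.

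We answer it in all dimensions, assuming only completeness and finite volume (Theorem \ref{thm-sym}). This is a consequence of a splitting theorem: if the universal cover of such an almost K\"ahler manifold has a non-flat irreducible symmetric factor, then the almost complex structure preserves this factor and is parallel on it (Theorem \ref{thm-split}). Nothing is assumed about the other factors. We also prove that an almost K\"ahler structure compatible with a compact quaternion-K\"ahler metric is K\"ahler (Theorem \ref{thm-qk}). Here no relation between the almost complex and the quaternionic structure is supposed. By Berger's classification, only the groups $SO(2m)$ and $U(m)$ remain as possible restricted holonomy groups of compact, locally irreducible, strictly almost K\"ahler manifolds (Corollary \ref{cor-hol}). Goldberg's conjecture \cite{Go}, that compact Einstein almost K\"ahler manifolds are K\"ahler, is not settled by this, but it follows for all locally homogeneous metrics (Corollary \ref{cor-hom}).

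Our starting point is an idea of K.-D.~Kirchberg \cite{Ki}. He added a divergence to the Weitzenb\"ock formula of \cite{Se}, \cite{ADM}. If the Ricci tensor is parallel, the resulting integrand is algebraic in the curvature and in $J$. The sign condition on $\Ric$ can then be replaced by a comparison of $\Ric$ with the star Ricci tensor, and Gray's identity gives integrability. We carry this out in two situations with negative Ricci curvature. On a symmetric space the integrand is a square, and the formula can be integrated along a single de Rham factor (Proposition \ref{prop-frozen}). In the quaternion-K\"ahler case a second divergence shows that the skew part of the star Ricci tensor compensates the negative Einstein constant (Proposition \ref{prop-qkint}). The extension of Sekigawa's method to shrinking Ricci solitons \cite{Xi} and the result of \cite{Fo} on closed quaternionic 4-forms concern different questions, and both need a non-negative constant.

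The use of Moore's ergodicity theorem in higher rank is modelled on N.~Mok's work on metric rigidity \cite{Mok}. Other borrowed ingredients are credited where they occur.

\section{Preliminaries}

Let $(M,g,J)$ be a connected almost K\"ahler manifold of dimension $2m$. We identify a skew endomorphism $A$ with the 2-form $g(A\cdot,\cdot)$, so that $J$ corresponds to the fundamental form $\Omega$. All tensors are extended complex multilinearly. We put
\[
(X\wedge Y)Z:=g(Y,Z)X-g(X,Z)Y,\qquad \la A,B\ra:=-\tr(AB),\qquad |A|^2:=\la A,\bar A\ra .
\]
Then
\begin{equation}\label{pair}
\la A,X\wedge Y\ra=-2g(AX,Y).
\end{equation}
The curvature tensor is $R(X,Y)=\nabla^2_{X,Y}-\nabla^2_{Y,X}$, and the curvature operator is defined by $\cR(X\wedge Y):=R(X,Y)$.

It is well known that $\Omega$ is co-closed and that $\nabla_{JX}J=\nabla_XJ\circ J$. The canonical connection
\[
D:=\nabla-\eta,\qquad \eta_X:=\tfrac12J\circ\nabla_XJ=\tfrac14[J,\nabla_XJ],
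\]
preserves $g$ and $J$. Let $V$ be the $i$-eigenbundle of $J$, let $(Z_a)$ be a local unitary frame of $V$, and write $\eta_a:=\eta_{Z_a}$ and $|\eta|^2:=\sum|\eta_a|^2$. We have
\[
\so(TM)\otimes\mathbb C=\fm^+\oplus\fm^0\oplus\fm^-,\qquad \fm^+:=V\wedge V,\quad \fm^0:=V\wedge\bar V,\quad \fm^-:=\bar V\wedge\bar V,
\]
with projections $\pi_+,\pi_0,\pi_-$. The summands are the eigenbundles of $\ad J$ for $2i,0,-2i$. For $Z,W,U\in V$, the equations $\nabla_{JX}J=\nabla_XJ\circ J$ and $d\Omega=0$ give
\begin{equation}\label{type}
\eta_Z\in\fm^-,\qquad \eta_Z\bar W=0,\qquad \eta_{\bar Z}W=0,
\end{equation}
\begin{equation}\label{cyc}
g(\eta_ZW,U)+g(\eta_WU,Z)+g(\eta_UZ,W)=0 .
\end{equation}
By (\ref{type}), the torsion of $D$ vanishes on $V\times\bar V$, and every section $U$ of $V$ satisfies
\begin{equation}\label{div}
\Div U=\sum_a g(D_{Z_a}U,\bar Z_a).
\end{equation}
Decomposing the relation
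\[
R(X,Y)=R^D(X,Y)+[\eta_X,\eta_Y]+(D_X\eta)_Y-(D_Y\eta)_X-\eta_{\eta_XY-\eta_YX}
\]
into types, we find, for $Z,W\in V$,
\begin{align}
\pi_-R(Z,W)&=(D_Z\eta)_W-(D_W\eta)_Z,\label{ca}\\
\pi_-R(Z,\bar W)&=-(D_{\bar W}\eta)_Z,\label{cb}\\
\pi_0R(Z,\bar W)&=R^D(Z,\bar W)+[\eta_Z,\eta_{\bar W}],\label{cc}
\end{align}
and $\pi_+R(Z,W)=-\eta_{\eta_ZW-\eta_WZ}$. We introduce the operators
\[
\cR':=\pi_+\circ\cR|_{\fm^+},\qquad \cR'':=\pi_-\circ\cR|_{\fm^+}
\]
and use their Hilbert--Schmidt norms. Thus $\cR''=0$ means that $g(R(V,V)V,V)=0$. By (\ref{cyc}), $\eta_ZW-\eta_WZ=-\sum_ag(\eta_aZ,W)\bar Z_a$. With (\ref{pair}) this yields Gray's identity \cite{Gr},
\begin{equation}\label{gray}
\cR'(A)=-\tfrac12\sum_a\la A,\eta_a\ra\,\bar\eta_a,\qquad\text{so that}\qquad |\eta|^2=-2\tr\cR' .
\end{equation}
In particular, $J$ is parallel if and only if $\cR'=0$.

If $M$ is compact and $\nabla\Ric=0$, then Kirchberg's formula \cite[(72), (74)]{Ki} reads
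\begin{equation}\label{kir}
\int_M\bigl(|\tilde R|^2+|\Ric_\star^-|^2+2\tr(\Ric_\star^+\circ\widetilde{\Ric})\bigr)=0 .
\end{equation}
Here $\Ric_\star^\pm$ are the parts of $\Ric_\star=-\cR(J)\circ J$ that commute and anticommute with $J$. In our notation,
\[
|\tilde R|^2=8|\cR'|^2+8|\cR''|^2,\qquad \widetilde{\Ric}=-\sum_a(\eta_a\bar\eta_a+\bar\eta_a\eta_a).
\]
If $\Ric=\lambda$, then $\Ric_\star^+=\lambda+2\widetilde{\Ric}$ by \cite[(49)]{Ki}. Since $J=i\sum Z_a\wedge\bar Z_a$, equation (\ref{cb}) turns (\ref{kir}) into
\begin{equation}\label{sek}
\int_M\Bigl(8|\cR'|^2+8|\cR''|^2+4\tr(\widetilde{\Ric}{}^2)+2\Bigl|\sum_a(D_{\bar Z_a}\eta)_{Z_a}\Bigr|^2+4\lambda|\eta|^2\Bigr)=0 .
\end{equation}
For $\lambda\ge0$ this gives Sekigawa's theorem \cite{Se} that $J$ is parallel.

Let $(\xi_\sigma)$ be a real orthonormal basis of the image of $\cR$ with $\cR(\xi_\sigma)=\mu_\sigma\xi_\sigma$. The $\xi_\sigma$ belong to the holonomy algebra, and the Hodge Laplacian on 2-forms is
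\begin{equation}\label{hodge}
\Delta A=\nabla^*\nabla A+\{\Ric,A\}-2\cR(A)=\nabla^*\nabla A-2\sum_\sigma\mu_\sigma[\xi_\sigma,[\xi_\sigma,A]] .
\end{equation}
Hence $\Delta$ commutes with the projection onto any parallel subbundle $\mathfrak f\subset\so(TM)$, as observed by Chern \cite{Ch}. On a complete manifold, a square integrable form with $\Delta A=0$ is closed and co-closed \cite{AV}. Denoting the $\mathfrak f$-component of $J$ by $J_{\mathfrak f}$, we obtain

\begin{lemma}\label{lem-proj}
If $M$ is complete and of finite volume, then $J_{\mathfrak f}$ is closed and co-closed for every parallel subbundle $\mathfrak f$.
\end{lemma}

Let $A$ be closed and co-closed, and suppose that $\nabla_XA=\sum g(\theta_\sigma,X)\zeta_\sigma$ at some point, with mutually orthogonal skew endomorphisms $\zeta_\sigma$. The equation $\delta A=0$ and the contraction of $dA=0$ with $\zeta_\rho$ give
\begin{equation}\label{contr}
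\sum_\sigma\zeta_\sigma\theta_\sigma=0,\qquad |\zeta_\rho|^2\theta_\rho+2\sum_\sigma\zeta_\sigma\zeta_\rho\theta_\sigma=0 .
\end{equation}

Finally, we recall two classes of metrics. Let $\mathbb K=\mathbb R,\mathbb C$ or $\mathbb H$, $d=\dim_{\mathbb R}\mathbb K$ and $n\ge2$. After scaling, the hyperbolic space $\mathbb KH^n$ has the curvature tensor
\begin{equation}\label{hyp}
R(X,Y)=-X\wedge Y-\sum_{s=1}^{d-1}\bigl(I_sX\wedge I_sY+2g(X,I_sY)I_s\bigr),
\end{equation}
where the $I_s$ are the usual local complex structures. Let $\fh$ be the parallel bundle with fibre $\so(n)$, $\mathfrak{su}(n)$ or $\mathfrak{sp}(n)$, respectively. Then $\cR\le0$, and $\cR$ acts on $\fh$ as the scalar $\mu=-d$.

A manifold of dimension $4n\ge8$ is quaternion-K\"ahler if its holonomy lies in $Sp(n)Sp(1)$. We use the following facts from \cite{Sa}, \cite[Chapter 14]{Be}. There is a parallel splitting $\so(TM)=\spo\oplus\fh\oplus\fe$, where $\spo$ is locally spanned by $I_1,I_2,I_3=I_1I_2$ and $\fh$ is its commutant. The metric is Einstein, $\lambda=(n+2)\mu$, and
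\begin{equation}\label{qk}
\cR=n\mu\,\pi_{\spo}+\mu\,\pi_\fh+\cW ,
\end{equation}
where $\cW$ is an algebraic curvature operator with values in $\fh$. If $\mu<0$, the metric is locally irreducible, and it is locally homothetic to $\mathbb HH^n$ on every open set where $\cW=0$. Moreover, for $\mu<0$,
\begin{equation}\label{sp1}
\text{every closed section of $\spo$ vanishes.}
\end{equation}
Indeed, write its covariant derivative as $\sum\theta_s\otimes I_s$. Evaluating its exterior derivative on $(X,Y,I_sY)$, with $Y$ a unit vector orthogonal to the quaternionic line of $X$, we get $\theta_s(X)=0$. So the section is parallel and commutes with the image of $\cR$, which contains $\spo$.

\section{Weitzenb\"ock formulas}

We begin with the symmetric case. Let $\fk$ be the image of $\cR$, which is then the holonomy algebra.

\begin{lemma}\label{lem-sym}
On a locally symmetric almost K\"ahler manifold we have
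\begin{equation}\label{w1}
2|\cR''|^2=\Div U_1,\qquad U_1:=\sum_{a,b}\bigl\la\eta_b,\overline{\cR''(Z_a\wedge Z_b)}\bigr\ra Z_a,
\end{equation}
\begin{equation}\label{w2}
8|\cR'|^2-8|\cR''|^2=\sum_{\sigma,\rho}\mu_\sigma\mu_\rho\la[J_\fk,\xi_\sigma],\xi_\rho\ra^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\nabla R=0$, we have $D_{\bar W}R=-\eta_{\bar W}\cdot R$ for $W\in V$. By (\ref{type}), this 4-tensor vanishes on $V$. Hence $D_{\bar W}\cR''=0$. Put $r_{ab}:=\cR''(Z_a\wedge Z_b)$. Then (\ref{div}) and (\ref{ca}) give
\[
\Div U_1=\sum_{a,b}\la(D_{Z_a}\eta)_{Z_b},\bar r_{ab}\ra=\tfrac12\sum_{a,b}|r_{ab}|^2 .
\]
This is (\ref{w1}), because $|Z_a\wedge Z_b|^2=2$ for $a\ne b$.

For (\ref{w2}) we compute $-\tr\bigl((\ad J\circ\cR)^2\bigr)$ in two ways. The eigenbundles of $\ad J$ give the left-hand side. The basis $(\xi_\sigma)$ gives $\sum\mu_\sigma\mu_\rho\la J,[\xi_\sigma,\xi_\rho]\ra^2$, and here $[\xi_\sigma,\xi_\rho]\in\fk$.
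\end{proof}

\begin{remark}
Pair the two expressions (\ref{hodge}) for $A=J$ with $\cR(J)$, and use that $\cR$ commutes with $\ad\fk$. This shows that the right-hand side of (\ref{w2}) equals $\tr(\Ric_\star\circ\Ric)-|\Ric_\star|^2$. So the integrand of (\ref{kir}) is $16|\cR''|^2$, and Lemma \ref{lem-sym} is a pointwise form of Kirchberg's formula.
\end{remark}

Now let $M$ be complete and of finite volume. Suppose that its universal cover is a Riemannian product $M_1\times M_2$, where $M_1=G/K$ is a non-flat irreducible symmetric space and $G$ is the identity component of its isometry group. The factor $M_2$ is arbitrary and may be a point. Passing to a finite cover, we may assume that the deck group $\Gamma$ lies in $G\times\mathrm{Iso}(M_2)$.

Write $\Omega=\Omega_1+\Omega_{12}+\Omega_2$ according to the bidegrees $(2,0)$, $(1,1)$, $(0,2)$ of the product. By Lemma \ref{lem-proj}, each summand is closed and co-closed. Comparing bidegrees, we see that
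\begin{equation}\label{parts}
\Omega_1,\ \Omega_{12},\ \Omega_2\ \text{ are closed and co-closed along each factor separately.}
\end{equation}
In particular, $\Omega_1$ is a form on $M_1$ and $\Omega_2$ is a form on $M_2$.

For $q\in M_2$, consider the symmetric space $M^q:=M_1\times T_qM_2$ with Euclidean second factor. Its tangent space at $(p,v)$ is $T_pM_1\oplus T_qM_2$, and we define $J^q$ at $(p,v)$ to be $J$ at $(p,q)$. The fundamental form of $J^q$ does not depend on $v$, and it is closed by (\ref{parts}). So $(M^q,J^q)$ is almost K\"ahler.

\begin{proposition}\label{prop-frozen}
For every $q\in M_2$, the structure $J^q$ satisfies $\cR''=0$. If its $\fk$-component is everywhere central in $\fk$, then $J^q$ is parallel.
\end{proposition}

\begin{proof}
The field $U_1$ of $(M^q,J^q)$ does not depend on $v$, so its divergence is that of its $M_1$-component. As $q$ varies, these components form a smooth vector field $U$ on $M_1\times M_2$ tangent to $M_1$. By (\ref{w1}), $\Div U$ at $(p,q)$ is the value of $2|\cR''|^2$ for $J^q$ at $(p,0)$.

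An element $(\gamma_1,\gamma_2)\in\Gamma$ induces an isometry $(\gamma_1,d\gamma_2)\colon M^q\to M^{\gamma_2q}$ which carries $J^q$ to $J^{\gamma_2q}$. Hence $U$ descends to $M$. By (\ref{gray}), it is bounded in terms of the curvature of $M_1$. Choose compactly supported cut-off functions $f_k\nearrow1$ with $|df_k|\le1/k$. Since the volume is finite, $\int f_k\Div U=-\int df_k(U)$ tends to zero. Thus $\cR''=0$. The second assertion follows from (\ref{w2}) and (\ref{gray}).
\end{proof}

For the rest of this section, $g$ is quaternion-K\"ahler and $J$ is a section of $\fh$. Then $\eta$ takes values in $\fh$, so $D$ preserves $\spo$. Locally we can write $V=H\otimes F$, where $H$ is an $SU(2)$-bundle on which $\spo$ acts, $F$ is Hermitian of rank $n$, and $D$ is a tensor product connection. We use unitary frames $Z_{\alpha i}=h_\alpha\otimes e_i$, where $\alpha=1,2$ and the volume form of $H$ has $\varepsilon_{12}=1$. We write $D_{\alpha i}$ and $D_{\overline{\alpha i}}$ for the tensorial derivatives along $Z_{\alpha i}$ and $\bar Z_{\alpha i}$. Repeated Latin indices are summed.

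The projection $\pi_\fh$ is the average over $Sp(1)$. Hence
\begin{equation}\label{avg}
\begin{aligned}
\pi_\fh(Z_{\alpha l}\wedge\bar Z_{\beta r})&=\tfrac12\delta_{\alpha\beta}(Z_{1l}\wedge\bar Z_{1r}+Z_{2l}\wedge\bar Z_{2r}),\\
\pi_\fh(Z_{\alpha l}\wedge Z_{\beta i})&=\tfrac12\varepsilon_{\alpha\beta}(Z_{1l}\wedge Z_{2i}+Z_{1i}\wedge Z_{2l}).
\end{aligned}
\end{equation}
Since $\spo\subset\fm^0$, it follows that $Z_{1l}\wedge Z_{1i}$ lies in the complexification of $\fe$. Let $E\in\spo\otimes\mathbb C$ be given by $Eh_2=h_1$ and $Eh_1=0$. By (\ref{pair}), the $\spo$-component of $Z_{1l}\wedge\bar Z_{2r}$ is $\frac1n\delta_{lr}E$. So (\ref{qk}) yields
\begin{equation}\label{known}
R(Z_{1l},Z_{1i})=0,\qquad R(Z_{1l},\bar Z_{2r})=\mu\,\delta_{lr}E .
\end{equation}

As $\eta$ commutes with $\spo$, we have
\[
g(\eta_{Z_{\alpha i}}Z_{\beta j},Z_{\gamma k})=\varepsilon_{\beta\gamma}N_{\alpha ijk}
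\]
with $N_{\alpha ijk}$ symmetric in $j,k$. By (\ref{cyc}) with $\beta=\alpha$, it is symmetric in $i,j,k$. By (\ref{cb}) and (\ref{avg}), there is a tensor $P$ with
\begin{equation}\label{defP}
D_{\overline{\beta r}}N_{\alpha ijk}=-g(R(Z_{\alpha i},\bar Z_{\beta r})Z_{1j},Z_{2k})=\delta_{\alpha\beta}P^r_{ijk}.
\end{equation}
We put
\[
b_{jk}:=P^r_{rjk},\qquad \mathring P^r_{ijk}:=P^r_{ijk}-\tfrac1{n+2}(\delta_{ri}b_{jk}+\delta_{rj}b_{ik}+\delta_{rk}b_{ij}),
\]
\[
C_{jk,pq}:=\sum_\alpha N_{\alpha ijk}\bar N_{\alpha ipq},\qquad c_{jp}:=C_{jk,pk}.
\]
Thus $C$ and $c$ are non-negative Hermitian operators on $S^2F^*$ and $F^*$. The squared norm of each of these tensors is the sum of the squared moduli of its components. We have
\begin{equation}\label{alg}
|P|^2=|\mathring P|^2+\tfrac3{n+2}|b|^2,\qquad 2|c|^2\le(n+1)|C|^2,
\end{equation}
and equality in the second relation forces $C$ to be a multiple of the identity. To see this, let $c_j$ be the eigenvalues of $c$ and put $\hat c:=\frac12(c\otimes1+1\otimes c)$ on $S^2F^*$. Then $|c|^2=\tr(C\hat c)\le|C||\hat c|$, and
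\[
|\hat c|^2=\sum_{j\le k}\tfrac14(c_j+c_k)^2\le\tfrac{n+1}2|c|^2,
\]
with equality only if all $c_j$ coincide.

\begin{lemma}\label{lem-qk}
The vector field $U_2:=\sum_\alpha(P^l_{ijk}\bar N_{\alpha ijk}-b_{jk}\bar N_{\alpha ljk})Z_{\alpha l}$ satisfies
\begin{equation}\label{w3}
\Div U_2=2|P|^2-2|b|^2-(n-1)\mu|N|^2+2|C|^2-2|c|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The tensor $W_{lijk}:=g(R(Z_{1l},Z_{2i})Z_{1j},Z_{2k})$ is symmetric in $l,i$ and in $j,k$ by (\ref{avg}). It is symmetric in $l,j$ by (\ref{known}) and the first Bianchi identity. So it is totally symmetric. By (\ref{ca}),
\[
D_{1l}N_{2ijk}=D_{2i}N_{1ljk}+W_{lijk}.
\]
The left-hand side is symmetric in $i,j,k$ and the right-hand side in $l,j,k$. Hence $D_{1l}N_{2ijk}$ is totally symmetric.

By (\ref{cc}) and (\ref{known}), $R^D(Z_{1l},\bar Z_{2r})$ acts on $H$ as $\mu\delta_{lr}E$ and on $F$ by $e_i\mapsto-N_{1liq}\bar N_{2rpq}e_p$. The Ricci identity for $N$ therefore reads
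\begin{multline*}
D_{1l}P^r_{ijk}-D_{\overline{2r}}D_{1l}N_{2ijk}=-\mu\delta_{lr}N_{1ijk}\\
+\bar N_{2rpq}(N_{1liq}N_{2pjk}+N_{1ljq}N_{2ipk}+N_{1lkq}N_{2ijp}).
\end{multline*}
We subtract the same equation with $l$ and $i$ interchanged, which removes the second derivatives of $N$ on the left. Then we contract $r$ with $l$ and multiply by $\bar N_{1ijk}$. With the matrices $(c_{\alpha\beta})_{jp}:=N_{\alpha jik}\bar N_{\beta pik}$, this gives
\[
(D_{1l}P^l_{ijk}-D_{1i}b_{jk})\bar N_{1ijk}=-(n-1)\mu\,N_{1ijk}\bar N_{1ijk}+2|c_{12}|^2-2\tr(c_{11}c_{22}).
\]
We add the corresponding equation for the frame $(h_2,-h_1)$. Since $c=c_{11}+c_{22}$ and $|C|^2=\sum|c_{\alpha\beta}|^2$, we obtain
\[
\sum_\alpha(D_{\alpha l}P^l_{ijk}-D_{\alpha i}b_{jk})\bar N_{\alpha ijk}=-(n-1)\mu|N|^2+2|C|^2-2|c|^2 .
\]
By (\ref{div}) and (\ref{defP}), the left-hand side is $\Div U_2-2|P|^2+2|b|^2$.
\end{proof}

\begin{proposition}\label{prop-qkint}
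Let $(M^{4n},g)$ be compact quaternion-K\"ahler, and let $J$ be an almost K\"ahler structure which is a section of $\fh$. Then
\begin{equation}\label{w4}
\int_M\Bigl((n-1)|\cR''|^2+2(n+2)|\mathring P|^2+3\bigl((n+1)|C|^2-2|c|^2\bigr)\Bigr)=0 .
\end{equation}
\end{proposition}

\begin{proof}
We have $|\eta|^2=2|N|^2$, and (\ref{gray}) gives $|\cR'|^2=|C|^2$. On $V=H\otimes F$ the endomorphism $\widetilde{\Ric}$ has the matrix $\delta_{\alpha\beta}c_{jp}$, so $\tr(\widetilde{\Ric}{}^2)=4|c|^2$. By (\ref{defP}), $|\sum(D_{\bar Z_a}\eta)_{Z_a}|^2=8|b|^2$. Thus (\ref{sek}) becomes
\[
\int_M\bigl(|\cR''|^2+|C|^2+2|c|^2+2|b|^2+(n+2)\mu|N|^2\bigr)=0 .
\]
The field $U_2$ does not depend on the frames, so it is globally defined. We multiply the last equation by $n-1$ and add $n+2$ times the integral of (\ref{w3}). By (\ref{alg}), the terms with $|b|^2$ cancel, and so do the terms with $\mu$.
\end{proof}

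\section{Applications}

We need two facts about the spaces $\mathbb KH^n$ of (\ref{hyp}). The first one is local. For $\mathbb K=\mathbb R$ it is the theorem of \cite{Ol}, \cite{OS1}, \cite{Ar}. In general it concerns structures with Gray's second curvature property, which were studied by P.-A.~Nagy \cite{Na}. We give a direct proof.

\begin{proposition}\label{prop-local}
Let $J$ be an almost K\"ahler structure on a connected open subset of $\mathbb KH^n$. Suppose that $J$ is a section of $\fh$ or, for $\mathbb K=\mathbb C$, that it differs from such a section by a constant multiple of $I_1$. Then $J$ is parallel.
\end{proposition}

\begin{proof}
The tensors $\nabla J$ and $\eta$ take values in $\fh$. So $\fh^-:=(\fh\otimes\mathbb C)\cap\fm^-$ is $D$-parallel, and $\eta$ defines a bundle map $N\colon V\to\fh^-$. Since $J$ lies in the holonomy algebra, $\cR$ commutes with $\ad J$ and preserves $\fm^+$ and $\fm^0$. Hence (\ref{ca}), (\ref{cb}) and (\ref{gray}) give
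\[
(D_ZN)W=(D_WN)Z,\qquad D_{\bar W}N=0,\qquad NN^*=-2\mu\qquad(Z,W\in V).
\]
Differentiating the third equation along $Z$ and using the second, we get $(D_ZN)N^*=0$. By the first equation, $D_WN=0$ for every $W$ in the image of $N^*$.

Let $(W_j)$ be a local unitary frame of this image. Then $R^D(W_j,\bar W_j)\cdot N=-D_{[W_j,\bar W_j]}N$, and therefore
\[
\tr\bigl((B\cdot N)N^*\bigr)=0,\qquad B:=\sum_jR^D(W_j,\bar W_j).
\]
Define real skew endomorphisms
\[
\phi:=i\sum_jW_j\wedge\bar W_j,\qquad \psi:=i\sum_j[\eta_{W_j},\eta_{\bar W_j}]\in\fh .
\]
By (\ref{cc}), $iB=\cR(\phi)-\psi$. Since $(B\cdot N)Z=[B,\eta_Z]-\eta_{BZ}$ and $N^*NW_j=-2\mu W_j$, equation (\ref{pair}) shows that the above trace equals $-i\la B,\psi-\mu\phi\ra$. Using $\cR(\psi)=\mu\psi$, we arrive at
\begin{equation}\label{three}
|\psi|^2-2\mu\la\phi,\psi\ra+\mu\la\cR(\phi),\phi\ra=0 .
\end{equation}
On $V$, the operator $-i\phi$ is an orthogonal projection, and $g(-i\psi Z,\bar Z)=\sum_j|\eta_{W_j}Z|^2\ge0$. Hence $\la\phi,\psi\ra\ge0$. As $\mu<0$ and $\cR\le0$, all terms of (\ref{three}) are non-negative. So $\psi=0$, which means that $N=0$.
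\end{proof}

The second fact is proved by the usual arguments for isoparametric hypersurfaces, which go back to \'E.~Cartan.

\begin{lemma}\label{lem-dist}
There is no harmonic function $u$ on $\mathbb KH^n$ with $|du|=1$.
\end{lemma}

\begin{proof}
Suppose that $u$ exists. Let $e$ be its gradient and $L:=\nabla e$. The integral curves of $e$ are complete geodesics. By (\ref{hyp}), $R(\cdot,e)e=-\Lambda^2$, where $\Lambda$ is $0$ on $e$, is $2$ on $\mathfrak z:=\mathrm{span}(I_se)$, and is $1$ on the orthogonal complement $\mathfrak v$ of these. Along an integral curve, $\Lambda$ is parallel and $L'=\Lambda^2-L^2$. Since $\tr L=0$, we have $\tr L^2=\tr\Lambda^2$.

The operator $Q:=\exp(-t\Lambda)(L+\Lambda)\exp(-t\Lambda)$ satisfies $Q'=-Q\exp(2t\Lambda)Q$. For a parallel unit vector $v$, the function $f:=g(Qv,v)$ thus satisfies $f'\le-f^2$ for $t\ge0$. It does not blow up, so $f(0)\ge0$. Hence $\Lambda+L\ge0$, and replacing $u$ by $-u$ gives $\Lambda-L\ge0$. The product of these two non-negative operators has trace zero, so it vanishes. Consequently,
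\[
L^2=-R(\cdot,e)e,\qquad [L,\Lambda]=0 .
\]
So $L$ has eigenvalues $\pm1$ on $\mathfrak v$ and $\pm2$ on $\mathfrak z$. Put $T(Y,Z,W):=g((\nabla_YL)Z,W)$. For eigenvectors $Y,Z,W$ with eigenvalues $y,z,w$, the derivative of the first equation and the Ricci identity give
\begin{align}
(z+w)\,T(Y,Z,W)&=-y\,g\bigl(R(Z,Y)e+R(Z,e)Y,W\bigr),\label{t1}\\
T(Y,Z,W)-T(Z,Y,W)&=g(R(Y,Z)e,W).\label{t2}
\end{align}

Let $\mathbb K=\mathbb R$. On $e^\perp$ both right-hand sides vanish. So $T$ is totally symmetric there and vanishes whenever two of the eigenvalues agree, that is, always. Hence the eigendistributions of $L$ are parallel on the level sets of $u$. Both occur, since $\tr L=0$. Mixed planes must then have intrinsic curvature $0$, but the Gauss equation gives $-2$.

Let $\mathbb K\ne\mathbb R$. As $\dim\mathfrak z$ is odd, we may assume that $\tr L|_{\mathfrak z}>0$ at a given point. Choose a complex structure $I\in\mathrm{span}(I_s)$ such that $W=Ie$ has eigenvalue $2$, and let $y=z=-1$. By (\ref{t1}) and the first Bianchi identity, the left-hand side of (\ref{t2}) equals $-3g(R(Y,Z)e,W)$. Thus
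\[
0=g(R(Y,Z)e,Ie)=-2g(Y,IZ).
\]
So the $(-1)$-eigenspace has at most half the dimension of $\mathfrak v$. This gives $\tr L|_{\mathfrak v}\ge0$ and $\tr L>0$, a contradiction.
\end{proof}

We can now prove the two main results on symmetric spaces.

\begin{theorem}\label{thm-split}
Let $(M,g,J)$ be a complete almost K\"ahler manifold of finite volume. Suppose that its universal cover is a Riemannian product $M_1\times M_2$, where $M_1$ is a non-flat irreducible symmetric space. Then the lift of $J$ is the product of a parallel complex structure on $M_1$ and an almost K\"ahler structure on $M_2$. In particular, $M_1$ is Hermitian symmetric.
\end{theorem}

\begin{proof}
We use the notation of Section 2, and $\fk$ denotes the holonomy algebra of $M_1$. By (\ref{parts}), we have to show that $\Omega_{12}=0$ and that $\Omega_1$ is parallel. For $v\in T_qM_2$, the 1-form $\alpha_v:=\Omega_{12}(v,\cdot)$ on $M_1$ is closed and co-closed by (\ref{parts}). Moreover,
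\begin{equation}\label{const}
|\alpha_v|^2=|v|^2-|\Omega_2(v,\cdot)|^2
\end{equation}
is constant on $M_1$.

If $J_\fk$ is everywhere central in $\fk$, the assertion follows from Proposition \ref{prop-frozen}. Indeed, each $J^q$ is then parallel, so it preserves the space $T_qM_2$ of vectors fixed by the holonomy group of $M^q$. We distinguish four cases.

\smallskip
(i) \emph{$M_1$ is of compact type.} Then $M_1$ is compact and simply connected, so $\alpha_v=0$. The harmonic form $\Omega_1$ on the compact symmetric space $M_1$ is parallel.

\smallskip
(ii) \emph{$M_1$ is of non-compact type and of rank at least $2$.} Let $\mathfrak g=\fk\oplus\fp$ be the Cartan decomposition and $\kappa$ the Killing form. The space $\mathcal P:=\Gamma\backslash(G\times M_2)$ is a principal $K$-bundle over $M$. The group $G$ acts on it from the right and preserves a finite measure. The section $J_\fk$ corresponds to a bounded $K$-equivariant map $j\colon\mathcal P\to\fk$, and covariant derivatives along $M_1$ correspond to the derivatives $Xj$ along $X\in\fp$.

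For $A\in\fk$ and $Y,Z\in\fp$, the number $g([A,Y],Z)$ is a fixed non-zero multiple of $\kappa(A,[Y,Z])$. Since $J_\fk$ is closed by Lemma \ref{lem-proj}, it follows that
\begin{equation}\label{closedk}
\kappa(Xj,[Y,Z])+\kappa(Yj,[Z,X])+\kappa(Zj,[X,Y])=0\qquad(X,Y,Z\in\fp).
\end{equation}
Let $\fa\subset\fp$ be maximal abelian, with root decompositions $\fp=\fa\oplus\sum\fp_\nu$ and $\fk=\fk_0\oplus\sum\fk_\nu$. Here $\fk_\nu=[\fa,\fp_\nu]$, and $\fk_0$ centralizes $\fa$. Given a root $\nu$, there is an $X\in\fa$ with $X\ne0$ and $\nu(X)=0$. We apply (\ref{closedk}) with $Y\in\fa$ and $Z\in\fp_\nu$. This shows that $\kappa(j,\xi)\in L^2(\mathcal P)$ is invariant under $\exp(\mathbb RX)$ for every $\xi\in\fk_\nu$.

We now use Moore's theorem \cite{Mo}: in a unitary representation of a connected non-compact simple Lie group with finite centre, a vector fixed by a non-compact closed subgroup is fixed by the whole group. Hence $\kappa(j,\xi)$ is $K$-invariant, and by equivariance $[j,\xi]=0$. The set of values of $j$ is $\mathrm{Ad}\,K$-invariant, so these values commute with the ideal of $\fk$ generated by all $\fk_\nu$. The complementary ideal lies in $\fk_0$. It therefore centralizes $\mathrm{Ad}(K)\fa=\fp$ and is zero. Thus $J_\fk$ is central.

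\smallskip
(iii) \emph{$M_1$ is the Cayley hyperbolic plane.} We show that $J_\fk$ is parallel along $M_1$, hence central. The algebraic fact behind this is contained in \cite{Ga}. The algebra $\fk=\mathfrak{spin}(9)$ has the orthogonal basis $\gamma_{ab}:=\gamma_a\gamma_b$, $a<b$, where $\gamma_1,\dots,\gamma_9$ are anticommuting symmetric involutions of $\mathbb R^{16}$. Along $M_1$, write
\[
\nabla_XJ_\fk=\sum_{a<b}g(\theta_{ab},X)\gamma_{ab},\qquad \theta_{ba}=-\theta_{ab},\qquad \chi_c:=\sum_a\gamma_a\theta_{ac}.
\]
By Lemma \ref{lem-proj} and (\ref{contr}), we have $\sum\gamma_c\chi_c=0$ and, for $c\ne d$,
\begin{align*}
0&=8\theta_{cd}+\sum_{a<b}[\gamma_{ab},\gamma_{cd}]\theta_{ab}
=8\theta_{cd}+2\sum_{a\ne c,d}(\gamma_{ad}\theta_{ac}-\gamma_{ac}\theta_{ad})\\
&=4\theta_{cd}+2\gamma_c\chi_d-2\gamma_d\chi_c .
\end{align*}
Applying $\gamma_c$ and summing over $c\ne d$, we get $4\chi_d+16\chi_d-2\chi_d=0$. So all $\chi_d$ vanish, and then so do all $\theta_{cd}$.

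\smallskip
(iv) \emph{$M_1=\mathbb KH^n$ with $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ and $n\ge2$.} By (\ref{const}) and Lemma \ref{lem-dist}, all $\alpha_v$ vanish. So $\Omega_{12}=0$, and $\Omega_1$ defines an almost K\"ahler structure on $M_1$, which we again call $J$. It satisfies $\cR''=0$ by Proposition \ref{prop-frozen}. (This algebraic condition is studied for general symmetric spaces in \cite{BR}.) By (\ref{hyp}), it implies
\begin{equation}\label{null}
\sum_sg(I_sZ,W)^2=-\tfrac13\,g(R(Z,W)W,Z)=0\qquad(Z,W\in V).
\end{equation}
It remains to verify the hypothesis of Proposition \ref{prop-local}. For $\mathbb K=\mathbb R$ there is nothing to prove.

For $\mathbb K=\mathbb C$, equation (\ref{null}) shows that $I_1$ preserves the maximal isotropic subspace $V$. So $J$ commutes with $I_1$, and $J=fI_1+J_\fh$ for a function $f$. By Lemma \ref{lem-proj}, $fI_1$ is closed. Since $n\ge2$, $f$ is constant.

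For $\mathbb K=\mathbb H$, the bilinear map $\beta(Z,W):=(g(I_sZ,W))_s\in\mathbb C^3$ takes only isotropic values on $V\times V$. So the spaces $\beta(Z,V)$ and $\beta(V,W)$ have dimension at most one. Suppose that $\beta(Z,W)$ and $\beta(Z',W')$ were independent. Then $\beta(Z,W')=\beta(Z',W)=0$, and $\beta(Z+Z',V)$ would contain both, which is impossible. Hence all values of $\beta$ lie on one isotropic line. After a rotation of $(I_1,I_2,I_3)$, this line is spanned by $(0,1,i)$, and $V$ is invariant under $I_1$ and $I_2+iI_3$.

Let $V_\pm$ be the $(\pm i)$-eigenspaces of $I_1$ in $V$. On $V_+$ we have $I_2+iI_3=2I_2$, so $I_2V_+\subset V_-$. By Lemma \ref{lem-proj} and (\ref{sp1}),
\[
0=\la J,I_1\ra=2(\dim V_+-\dim V_-).
\]
Therefore $I_2V=V$, and $J$ is a section of $\fh$.
\end{proof}

\begin{theorem}\label{thm-sym}
Every complete locally symmetric almost K\"ahler manifold of finite volume is K\"ahler. In particular, this holds for every compact one.
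\end{theorem}

\begin{proof}
We apply Theorem \ref{thm-split} to each non-flat irreducible factor of the universal cover. The lift of $J$ is then a product of parallel structures and an almost K\"ahler structure on the Euclidean factor. The latter is parallel by (\ref{gray}).
\end{proof}

\begin{remark}
The examples of \cite{OS2} and \cite{ADM} show that finite volume cannot be omitted in either theorem. Flat factors must be excluded in Theorem \ref{thm-split}, because the Kodaira--Thurston manifold has almost K\"ahler metrics which are Riemannian products of a circle and a nilmanifold \cite[Example 1]{AD}.
\end{remark}

We turn to the integral formula (\ref{w4}).

\begin{proposition}\label{prop-h}
Let $(M^{4n},g)$ be a compact quaternion-K\"ahler manifold with $\lambda<0$. Then every almost K\"ahler structure which is a section of $\fh$ is parallel.
\end{proposition}

\begin{proof}
By (\ref{w4}) and (\ref{alg}), we have $\cR''=0$, $\mathring P=0$ and $C=t\cdot\mathrm{id}$ for a function $t\ge0$. Suppose that the open set $O:=\{t>0\}=\{\nabla J\ne0\}$ is not empty.

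We first show that $b=0$ on $O$. Put
\[
T_{l,ijkp}:=-g((\nabla_{Z_{1l}}R)(Z_{1i},Z_{2j})Z_{1k},Z_{2p}).
\]
Since $\cR$ vanishes on the parallel bundle $\fe$, so does $\nabla\cR$. The second Bianchi identity for $Z_{1l},Z_{1i},Z_{2j}$ then shows that $T$ is symmetric in $l,i$. Since $\cR''=0$, the 4-tensor $D_{Z_{1l}}R$ vanishes on $V$, and only the action of $\eta_{Z_{1l}}$ contributes to $T$. We have
\[
\eta_{Z_{1l}}Z_{1i}=N_{1lir}\bar Z_{2r},\qquad \eta_{Z_{1l}}Z_{2j}=-N_{1ljr}\bar Z_{1r}.
\]
So (\ref{defP}) gives
\[
T_{l,ijkp}=N_{1lir}P^r_{jkp}+N_{1ljr}P^r_{ikp}+N_{1lkr}P^r_{ijp}+N_{1lpr}P^r_{ijk}.
\]
Hence $T$ is symmetric in all five indices.

Regard $b$ as a quadratic and $N_1,N_2$ as cubic polynomials on a fibre of $F$. Since $\mathring P=0$,
\[
T_{l,ijkp}\,x^ix^jx^kx^p\,dx^l=\tfrac4{n+2}\,b\,dN_1 .
\]
The left-hand side is closed, so $db\wedge dN_1=0$. Contraction with the Euler field gives $2b\,dN_1=3N_1\,db$, and the same holds for $N_2$. If $b\ne0$, then $N_1^2$ and $N_2^2$ are constant multiples of $b^3$. So $N_1$ and $N_2$ are multiples of the cube of one linear form, and $C$ has rank at most one. On $O$ this is impossible, as $n\ge2$.

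Thus $P=0$ and $U_2=0$ on $O$. There we have $|C|^2=t|N|^2$ and $2|c|^2=(n+1)t|N|^2$, so (\ref{w3}) gives $t=-\mu$. Since $\cR''=0$ and $P=0$, the operator $\cR$ preserves $\fm^+$. By (\ref{gray}), it acts on $(\fh\otimes\mathbb C)\cap\fm^+$ as $-t=\mu$. By (\ref{qk}), $\cW$ therefore vanishes on $\fm^\pm$ and takes values in $\fm^0$.

The first Bianchi identity and (\ref{avg}) now yield
\[
\cW(Z_{1l}\wedge\bar Z_{1r})Z_{2i}=\cW(Z_{2i}\wedge\bar Z_{1r})Z_{1l}=0 .
\]
As $\cW(Z_{1l}\wedge\bar Z_{1r})\in\fm^0$ commutes with $\spo$, it vanishes. By (\ref{avg}), $\cW=0$ on $O$. Then Proposition \ref{prop-local} shows that $J$ is parallel on $O$, a contradiction.
\end{proof}

\begin{theorem}\label{thm-qk}
Let $(M,g)$ be a compact quaternion-K\"ahler manifold of dimension $4n\ge8$. Then every almost K\"ahler structure compatible with $g$ is K\"ahler.
\end{theorem}

\begin{proof}
By (\ref{sek}), we may assume that $\lambda<0$. By Lemma \ref{lem-proj} and (\ref{sp1}), $J=J_\fh+J_\fe$, and both summands are closed and co-closed. U.~Semmelmann and G.~Weingart \cite{SW} proved that, on a compact quaternion-K\"ahler $4n$-manifold of negative scalar curvature, every harmonic form of degree less than $n$ is $\spo$-invariant. For $n\ge3$ this gives $J_\fe=0$, and Proposition \ref{prop-h} applies.

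Let $n=2$. The trace-free symmetric endomorphisms commuting with $\spo$ form a parallel bundle of rank 5. It has local frames of anticommuting involutions $\gamma_1,\dots,\gamma_5$, with $\gamma_1\gamma_2\gamma_3=\pm\gamma_4\gamma_5$. The products $\gamma_p\gamma_q$, $p<q$, span $\fh$, and the products $\gamma_pI_s$ span $\fe$. Write
\[
\nabla_XJ_\fe=\sum_{p,s}g(\theta_{ps},X)\gamma_pI_s,\qquad u_p:=\sum_sI_s\theta_{ps},\qquad v_s:=\sum_p\gamma_p\theta_{ps}.
\]
Since $|\gamma_qI_t|^2=8$ and $\gamma_pI_s\gamma_qI_t=(2\delta_{pq}-\gamma_q\gamma_p)(-2\delta_{st}-I_tI_s)$, the equations (\ref{contr}) become $\sum\gamma_qu_q=0$ and $I_tu_q=\gamma_qv_t$. Applying $\gamma_q$ to the latter and summing over $q$, we get $v_t=0$. Hence
\begin{equation}\label{fueter}
\sum_sI_s\theta_{qs}=0\qquad(q=1,\dots,5).
\end{equation}

At any point, the frames can be chosen such that $J_\fe=\sum_{s=1}^3a_s\gamma_sI_s$ with $a_s\ge0$. Let $J_\fh^{(s)}$ be the sum of those terms of $J_\fh$ which do not contain $\gamma_s$. The equation $J^2=-1$ gives
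\[
J_\fh^2=-1+a_1^2+a_2^2+a_3^2,\qquad a_1J_\fh^{(1)}=-a_2a_3\,\gamma_1\gamma_2\gamma_3,
\]
together with the cyclic permutations of the second equation. If two of the $a_s$ are non-zero, then all three are. In this case $J_\fh=-a\gamma_1\gamma_2\gamma_3$ with $a=a_1=a_2=a_3=\frac12$. Since $M$ is connected, either this holds everywhere, or at most one $a_s$ is non-zero at each point.

In the latter case, near a point with $J_\fe\ne0$ we can write $J_\fe=a_1\gamma_1I_1$ in smooth frames. Then $\theta_{qs}=0$ for $q,s\ne1$, and (\ref{fueter}) gives $\theta_{q1}=0$ for $q\ne1$. So $\gamma_1$ is parallel, contrary to local irreducibility. Thus $J_\fe=0$, and Proposition \ref{prop-h} applies.

In the former case, $2J_\fh$ is itself an almost K\"ahler structure. It is parallel by Proposition \ref{prop-h}. So the span of $\gamma_1,\gamma_2,\gamma_3$, which is its commutant in the rank 5 bundle, is parallel. Since $2J_\fe$ defines an isometry of $\spo$ onto this span, we have $\theta_{4s}=\theta_{5s}=0$ and $\theta_{st}=-\theta_{ts}$ for $s,t\le3$. Now (\ref{fueter}) reads
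\[
\theta_{12}=-I_1\theta_{31},\qquad \theta_{23}=-I_2\theta_{12},\qquad \theta_{31}=-I_3\theta_{23}.
\]
This gives $\theta_{12}=-I_1I_3I_2\theta_{12}=-\theta_{12}$. Hence all $\theta_{ps}$ vanish, and $J$ is parallel.
\end{proof}

By the theorem of Berger and Simons \cite[Chapter 10]{Be}, a locally irreducible metric in dimension $2m$ whose restricted holonomy group is neither $SO(2m)$ nor $U(m)$ is locally symmetric, quaternion-K\"ahler or Ricci-flat. So Theorems \ref{thm-sym} and \ref{thm-qk} and formula (\ref{sek}) imply

\begin{corollary}\label{cor-hol}
A compact, locally irreducible almost K\"ahler manifold of dimension $2m$ which is not K\"ahler has restricted holonomy group $SO(2m)$ or $U(m)$.
\end{corollary}

C.~B\"ohm and R.~Lafuente \cite{BL} proved that a compact locally homogeneous Einstein manifold of negative scalar curvature is locally symmetric. Together with Theorem \ref{thm-sym} and (\ref{sek}), this gives

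\begin{corollary}\label{cor-hom}
A compact Einstein almost K\"ahler manifold whose metric is locally homogeneous is K\"ahler.
\end{corollary}

In Corollary \ref{cor-hom} the almost complex structure is not assumed to be invariant under local isometries.

\end{document}
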